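\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bt}{\mathbf{t}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Zero-dispersion limit of $\hbar$-Lax systems with arbitrary initial data: The KdV hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the zero-dispersion limit of the Korteweg--de Vries equation exists, at all times, for every real square integrable initial datum on the line or on the circle. No assumption is made on the shape or regularity of the datum, and it is not replaced by a soliton ensemble. We characterize the limit by a subharmonicity condition in the spectral parameter, which for a single well reduces to the variational conditions of Lax and Levermore. More generally, we obtain a hydrodynamic limit: for any family of solutions that is uniformly locally bounded in $L^2$, the limiting local density of states at time zero determines it at all times. On the line, the result extends to all flows of the KdV hierarchy. Finally, we apply the theory to non-oscillatory solutions, to data with several wells and to soliton gases.
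\end{abstract}

\tableofcontents

\section{Introduction and summary of the results}

The Painlev\'e $1$ hierarchy is a reduction of the KdV hierarchy. In the Lax pairs constructed by Marchal and Alameddine \cite{MA}, the last auxiliary system is, after a rescaling of its time, the Schr\"odinger equation $\hbar^2\psi_{xx}=(\lambda+u)\psi$. Solutions that are formal power series in $\hbar$ have a classical spectral curve of genus zero, and the role of the limit $\hbar\to0$ is one of the questions left open in \cite{MA}. These series, like their Borel sums \cite{AMNO}, only describe solutions that do not oscillate. For the KdV equation
\begin{equation}\label{KdV}
u_t=6uu_x-\hbar^2u_{xxx},
\end{equation}
the non-oscillatory regime ends at the gradient catastrophe, where the local profile is given by the Painlev\'e $1$ hierarchy \cite{Dub,CG,Cl}. Oscillations of wavelength of order $\hbar$ then appear, and only a weak limit can be expected. The basic question on the limit $\hbar\to0$ is whether this weak limit exists.

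\medskip

Lax and Levermore \cite{LL} answered it for data forming a single negative well, after replacing them by nearby reflectionless potentials depending on $\hbar$. Venakides treated a positive hump and periodic data \cite{V1,V2}, again under assumptions on their shape. For analytic data, steepest descent gives strong asymptotics \cite{DVZ,CG}. All these works start from asymptotic formulas for the spectral data. Such formulas are not available in general: with several wells, tunnelling makes the gaps between eigenvalues and the norming constants very sensitive to $\hbar$. For the Benjamin--Ono equation, G\'erard \cite{Ger} obtained the limit for all data in $L^2\cap L^\infty$ from an explicit solution formula (see also \cite{GGM}). To our knowledge, no such result was known for KdV. A related problem concerns data that already oscillate at scale $\hbar$. These are expected to follow the kinetic equation of El \cite{El}. Rigorous results of this type exist for the box-ball system \cite{CS} and for the Toda lattice at thermal equilibrium \cite{Agg}.

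\medskip

The purpose of this article is to solve both problems. In particular, \textbf{for every real $u_0\in L^2$, on the line or on the circle, the solution of \eqref{KdV} with datum $u_0$ has a weak limit as $\hbar\to0$ at every time.} The limit is read off from the expansion at infinity of the unique function $\varphi(\lambda)\sim\Re(x\lambda^{1/2}-4t\lambda^{3/2})$, harmonic off the real axis, such that
\begin{equation}\label{IntroCond}
\lambda\longmapsto\Big|\varphi(\lambda)-\Re\int_0^y\sqrt{\lambda+u_0(y')}\,dy'\Big|\quad\text{is subharmonic on $\C$ for every $y\in\R$.}
\end{equation}

Our strategy uses no asymptotics of scattering data. The transfer matrix of the Lax system between two points of space-time is entire in $\lambda$, so the logarithm of its norm is subharmonic. Off the real axis, this logarithm is close to the absolute value of the difference of two harmonic functions. This gives \eqref{IntroCond} for every subsequential limit, and we show that \eqref{IntroCond} has only one solution.

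Several ingredients are classical. The use of Weyl solutions and of the diagonal Green function goes back to Johnson and Moser \cite{JM} (see also \cite{KV}), and the subharmonicity of Lyapunov exponents was exploited by Craig and Simon \cite{CrS}. Condition \eqref{IntroCond} is analogous to the subharmonicity of the distance between harmonic maps to a tree \cite{GS}, and such maps are related to WKB analysis in \cite{KNPS}. The labels of Section \ref{SecLabels} resemble the coordinates used to integrate generalized hydrodynamics in \cite{HD}.

\medskip

The results are organized as follows.
\begin{itemize}
\item Estimates on the Lax system that are uniform in $\hbar$ and only require a local $L^2$ bound are given in Propositions \ref{PropTransfer} and \ref{PropAsymp}.
\item The limit problem is stated in Definition \ref{DefProblem}. Proposition \ref{PropLimits} shows that every subsequential limit solves it, and Theorem \ref{ThmUnique} shows that its solution is unique.
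\item The hydrodynamic limit, for KdV and for the higher flows on the line, is Theorem \ref{ThmHydro}.
\item The existence of the zero-dispersion limit for all $L^2$ data is Theorem \ref{ThmMain}.
\item An explicit boundary value problem for the limit is given in Theorem \ref{ThmLabels}, and a maximum principle in Corollary \ref{CorMax}.
\item The relation with the genus zero curve, with the Lax--Levermore problem and with the kinetic equation is explained in Section \ref{SecExamples}.
\end{itemize}

Let us stress that the convergence is weak and comes without a rate. Moreover, the solutions of the Painlev\'e $1$ hierarchy itself are unbounded in $x$ and lie outside our hypotheses.

\section{Lax systems and Weyl solutions}

\subsection{Admissible families of solutions}

Let $d\geq1$, $\bt=(t_1,\dots,t_d)$ and $p=(x,\bt)$. The first $d$ flows of the KdV hierarchy are the compatibility conditions of
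\begin{equation}\label{Lax}
\hbar^2\psi_{xx}=(\lambda+u)\psi,\qquad \partial_{t_j}\psi=B_j\psi_x-\tfrac12(\partial_xB_j)\psi .
\end{equation}
Here $B_j$ is the usual Lenard polynomial in $\lambda$. Its coefficients are differential polynomials in $u$, and $B_j=(-4\lambda)^j$ when $u=0$. In particular $B_1=2u-4\lambda$ gives \eqref{KdV} with $t=t_1$.

For the vector $(\psi,\hbar\psi_x)^t$, the system \eqref{Lax} is of first order, with traceless matrices that are polynomial in $\lambda$. Its transfer matrix $M(p,p';\lambda)$ from $p'$ to $p$ is therefore \emph{entire in $\lambda$}, with determinant $1$.

We write $\|f\|_q=\sup_x\|f\|_{L^q(x,x+1)}$ for the uniformly local norms, and take $0<\hbar\leq\frac12$.

\begin{definition}[Admissible families]\label{DefAdm}
A family $(u^\hbar)$ of real smooth solutions of the first $d$ flows is admissible if one of the following holds.
\begin{itemize}
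\item[(A)] We have $d=1$. For each $T$, every derivative of each $u^\hbar$ is bounded on $\R\times[-T,T]$, and $\sup_{\hbar,\,|t|\leq T}\|u^\hbar(\cdot,t)\|_2<\infty$.
\item[(B)] Each $u^\hbar(\cdot,\bt)$ is a Schwartz function, locally uniformly in $\bt$, and $\sup_\hbar\|u^\hbar(\cdot,0)\|_{L^2(\R)}<\infty$.
\end{itemize}
\end{definition}

The only bounds required to be uniform in $\hbar$ are the $L^2$ bounds. The flows conserve $\int u^2$. Hence the bound in (B) holds at all times, and (A) holds for smooth decaying data, or smooth data with a fixed period, that are bounded in $L^2$. From now on the family is admissible, and we often drop the index $\hbar$.

For $\lambda\in\C\setminus\R$ we put
\begin{equation}
k=\sqrt\lambda\ \ (\Re k>0),\quad \eta=|\Im\lambda|,\quad\Lambda=1+|\lambda|,\quad\omega=\frac{\Lambda}{\eta},\quad
\theta(p;\lambda)=k\Big(x+\sum_{j=1}^d(-4\lambda)^jt_j\Big).
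\end{equation}
The notation $A\lesssim B$ means $|A|\leq C\omega^NB$, with $C$ and $N$ independent of $\hbar$ and $\lambda$. For instance $1/\eta\lesssim\Lambda^{-1}$ and $1/\Re k\lesssim\Lambda^{-1/2}$, since $\eta\leq2|k|\Re k$.

\subsection{Weyl solutions and local density of states}

For $\lambda\notin\R$, let $\psi_\pm$ be nonzero solutions of \eqref{Lax} that are square integrable at $x=\pm\infty$ when $\bt=0$. They remain so at all times, because the matrices of the time equations are bounded in $x$. Put $m_\pm=\hbar\partial_x\psi_\pm/\psi_\pm$. Integrating $\hbar^2\partial_x\Im(\bar\psi\psi_x)=\Im\lambda\,|\psi|^2$ shows that $\psi_\pm$ never vanish and that
\begin{equation}\label{Weyl}
|\psi_-|^2\Im m_-=\frac{\Im\lambda}{\hbar}\int_{-\infty}^x|\psi_-|^2,\qquad
|\psi_+|^2\Im m_+=-\frac{\Im\lambda}{\hbar}\int_x^{\infty}|\psi_+|^2 .
\end{equation}

\begin{definition}[Phase and diagonal Green function]
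We define
\begin{equation}
\Phi^\hbar(p;\lambda)=\hbar\log\frac{\psi_-(p;\lambda)}{\psi_-(0;\lambda)},\qquad\varphi^\hbar=\Re\Phi^\hbar,\qquad g=\frac1{m_--m_+},
\end{equation}
where the logarithm is continuous in $p$ and vanishes at $p=0$.
\end{definition}

The functions $\Phi^\hbar$ and $g$ are holomorphic on $\C\setminus\R$ and commute with complex conjugation. If $G$ is the kernel of $(-\hbar^2\partial_x^2+u+\lambda)^{-1}$, then
\[
g=\hbar G(x,x)=\int\frac{d\mu_p(E)}{E+\lambda},
\]
where the positive measure $\mu_p$ is the local density of states.

\begin{proposition}\label{PropTransfer}
For times in a compact set, there is a constant $C$ such that
\begin{equation}\label{Transfer}
\Big|\,\hbar\log\|M(p,p';\lambda)\|-|\varphi^\hbar(p;\lambda)-\varphi^\hbar(p';\lambda)|\,\Big|\leq C\hbar\log(\omega\Lambda/\hbar).
\end{equation}
Moreover $\varphi^\hbar(x,\bt;\lambda)-\varphi^\hbar(x',\bt;\lambda)\geq-C\hbar\log(\omega\Lambda/\hbar)$ whenever $x\geq x'$.
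\end{proposition}
\begin{proof}See Appendix \ref{AppTransfer}.\end{proof}

\subsection{Asymptotics at infinity}

Let $K(y)=\frac k\hbar e^{-2k|y|/\hbar}$, so that $\int K=1$.

\begin{proposition}\label{PropAsymp}
Uniformly for times in a compact set and $x,x'\in\R$, we have
\begin{equation}\label{EstG}
\Big\|g-\frac1{2k}\Big\|_2\lesssim\Lambda^{-3/2},\qquad\Big\|g-\frac1{2k}+\frac{K*u}{4k^3}\Big\|_1\lesssim\Lambda^{-5/2},
\end{equation}
\begin{equation}\label{EstDer}
\Big|\partial_\lambda\big(\Phi^\hbar(x,\bt)-\Phi^\hbar(x',\bt)\big)-\int_{x'}^xg\,\Big|\leq\frac{2\hbar}\eta .
\end{equation}
If $\hbar$ is small enough and $\Lambda\leq\hbar^{-4}$, we also have, for $0\leq h\leq1$,
\begin{equation}\label{EstX}
\Phi^\hbar(x+h,\bt)-\Phi^\hbar(x,\bt)-hk\lesssim h^{1/2}\Lambda^{-1/2}+\hbar|\log\hbar|,
\end{equation}
and, for $p$ in a compact set,
\begin{equation}\label{EstP}
\Phi^\hbar(p)-\theta(p)\lesssim\Lambda^{-1/2}+\hbar|\log\hbar| .
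\end{equation}
\end{proposition}
\begin{proof}See Appendix \ref{AppAsymp}.\end{proof}

\section{Classical limits of the phase}

\subsection{Two lemmas on subharmonic functions}

We call a function defined on $\C\setminus\R$ \emph{subharmonic on $\C$} if it agrees almost everywhere with a subharmonic function. The first lemma is an elementary case of a theorem of Domar \cite{Do}.

\begin{lemma}\label{LemDomar}
If $v\geq0$ is subharmonic on $\C$ and $v\leq A\eta^{-N}$ for $|\lambda|\leq2r$, then $v\leq C_NAr^{-N}$ for $|\lambda|\leq r$.
\end{lemma}
\begin{proof}
We may assume $A=r=1$. Let $S(\rho)=\sup_{|\lambda|\leq\rho}v$. Apply the mean value inequality on discs of radius $\delta$, and split each disc along $\eta=\epsilon\delta$. This gives $S(\rho)\leq2\epsilon S(\rho+\delta)+(\epsilon\delta)^{-N}$ when $\rho+\delta\leq\frac32$. Take $\epsilon=2^{-N-2}$ and iterate from $\rho=1$ with $\delta_j=2^{-j-2}$, $j\geq0$. Since $S(\frac32)<\infty$, we obtain $S(1)\leq\sum_j(2\epsilon)^j(\epsilon\delta_j)^{-N}$, which is a convergent series.
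\end{proof}

\begin{lemma}\label{LemLiouville}
If $v\geq0$ is subharmonic on $\C$, has polynomial growth, and tends to $0$ along every non-real ray, then $v=0$.
\end{lemma}
\begin{proof}
Divide the plane into finitely many narrow sectors bounded by non-real rays. By the Phragm\'en--Lindel\"of principle, $v$ is bounded in each of them. A bounded subharmonic function on $\C$ is constant.
\end{proof}

\subsection{Subsequential limits}

\begin{proposition}\label{PropLimits}
Let $\hbar\to0$ along a sequence, and let $p^\hbar\to p$ and $\tilde p^\hbar\to\tilde p$. Along a subsequence, $\Phi^\hbar(p^\hbar;\cdot)$ and $\Phi^\hbar(\tilde p^\hbar;\cdot)$ converge locally uniformly on $\C\setminus\R$. Let $\Phi,\tilde\Phi$ be any such limits and $\varphi,\tilde\varphi$ their real parts. Then:
\begin{itemize}
\item[(i)] $|\varphi-\tilde\varphi|$ is subharmonic on $\C$.
\item[(ii)] $\Phi-\theta(p)\lesssim\Lambda^{-1/2}$ and $\varphi=O(\Lambda^{d+1/2})$.
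\item[(iii)] $\varphi\geq\tilde\varphi$ if $p^\hbar=(x,\bt)$ and $\tilde p^\hbar=(x',\bt)$ with $x\geq x'$.
\end{itemize}
\end{proposition}
\begin{proof}
The existence of limits and the first estimate in (ii) follow from \eqref{EstP} and Montel's theorem.

The functions $v^\hbar=\hbar\log\|M(p^\hbar,\tilde p^\hbar;\cdot)\|$ are subharmonic on $\C$, and nonnegative because $\det M=1$. By \eqref{Transfer} and \eqref{EstP}, they are bounded by $C\eta^{-N}$ on each disc for small $\hbar$. Lemma \ref{LemDomar} shows that they are locally uniformly bounded. By \eqref{Transfer}, they converge to $|\varphi-\tilde\varphi|$ off $\R$, hence in $L^1_{\rm loc}(\C)$. This proves (i).

Taking $\tilde p^\hbar=0$ shows that $|\varphi|$ is subharmonic. Since $\varphi\lesssim\Lambda^{d+1/2}$, Lemma \ref{LemDomar} gives the second estimate in (ii). Finally, (iii) follows from the last statement of Proposition \ref{PropTransfer}.
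\end{proof}

\subsection{Initial profiles and the limit problem}

\begin{definition}[Initial profile]
The family has an initial profile if its local density of states converges at time zero, in the sense that $\int_0^yg(x,0;\lambda)\,dx$ has a limit as $\hbar\to0$ for all $y\in\R$ and $\lambda\notin\R$.
\end{definition}

In this case, \eqref{EstDer} determines the derivative of any limit of $\Phi^\hbar(y,0;\cdot)$, and Proposition \ref{PropLimits}(ii) determines the constant of integration. Thus
\begin{equation}
\varphi_y(\lambda)=\lim_{\hbar\to0}\varphi^\hbar(y,0;\lambda)
\end{equation}
exists, and we call $(\varphi_y)_{y\in\R}$ the initial profile. Note that $\varphi_0=0$. By \eqref{EstG} and the Arzel\`a--Ascoli theorem, every admissible family has an initial profile along some subsequence.

\begin{proposition}\label{PropProfile}
For every $r\geq1$ there are $c,C>0$ such that
\begin{equation}\label{Profile}
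c\,h^{5/4}\eta\leq\varphi_{y+h}(\lambda)-\varphi_y(\lambda)\leq Ch^{1/2}\qquad\text{for } y\in\R,\ 0<h\leq1,\ |\lambda|\leq r.
\end{equation}
\end{proposition}
\begin{proof}
By Proposition \ref{PropLimits}, $\gamma=\varphi_{y+h}-\varphi_y$ is nonnegative and subharmonic on $\C$. The upper bound follows from \eqref{EstX} and Lemma \ref{LemDomar}.

Estimate \eqref{EstX} also gives $\gamma(is)\geq h\sqrt{s/2}-Ch^{1/2}s^{-1/2}$ for $s\geq1$. Choose $s=Ah^{-1/2}$ with $A\geq r$ large, so that $\gamma(is)\geq h^{3/4}$. Harnack's inequality in the half-plane gives $\gamma(\lambda)\geq\frac{\eta}{4s}\gamma(is)$ for $|\lambda|\leq s$. This is the lower bound.
\end{proof}

\begin{definition}[Limit problem]\label{DefProblem}
Given an initial profile and a point $p$, a solution of the limit problem at $p$ is a real harmonic function $\varphi$ on $\C\setminus\R$, with $\varphi(\bar\lambda)=\varphi(\lambda)$, such that:
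\begin{itemize}
\item[(S1)] $|\varphi-\varphi_y|$ is subharmonic on $\C$ for every $y\in\R$.
\item[(S2)] $\varphi$ has polynomial growth, and $\varphi-\Re\theta(p)\to0$ at infinity along every non-real ray.
\end{itemize}
\end{definition}

\section{Uniqueness for the limit problem}

The difference of two solutions need not be continuous a priori on the real axis. We therefore use test functions rather than a pointwise maximum principle. Integrals involving gradients are taken over $\C=\R^2$, and $f_+=\max(f,0)$.

\begin{lemma}\label{LemTest}
(a) Let $f\in H^1_{\rm loc}\cap L^\infty_{\rm loc}$. Suppose that $\int\nabla f\cdot\nabla\zeta\leq0$ for all $\zeta=\xi\min(1,f_+/\delta)$, where $\delta>0$ and $0\leq\xi\in C_c^\infty$. Then $f_+$ is subharmonic.

(b) Let $v$ be harmonic on $\C\setminus\R$, with $v(\bar\lambda)=v(\lambda)$ and $|v|$ subharmonic on $\C$. Then $v\in H^1_{\rm loc}\cap L^\infty_{\rm loc}$, and
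\begin{equation}\label{Test}
\int\nabla v\cdot\nabla\zeta\leq0
\end{equation}
for every compactly supported $\zeta\in H^1$ with $\zeta\geq0$ and $\zeta=0$ almost everywhere on $\{v\leq0\}$. In particular, $v_+$ is subharmonic.
\end{lemma}
\begin{proof}
(a) The term in which the derivative falls on $\min(1,f_+/\delta)$ is nonnegative. Dropping it and letting $\delta\to0$ gives $\int\nabla f_+\cdot\nabla\xi\leq0$.

(b) A nonnegative subharmonic function is locally bounded, and lies in $H^1_{\rm loc}$ by Caccioppoli's inequality. Since $|\nabla v|=|\nabla|v||$ almost everywhere, $v$ is in $H^1$ on every half-disc centred on $\R$. It is even in $\Im\lambda$, hence it lies in $H^1_{\rm loc}(\C)$. Now $\nabla\zeta=0$ almost everywhere on $\{v\leq0\}$, so $\int\nabla v\cdot\nabla\zeta=\int\nabla|v|\cdot\nabla\zeta\leq0$.
\end{proof}

The next proposition expresses that bounded parts of the spectrum travel at finite speed.

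\begin{proposition}\label{PropSandwich}
Let $\varphi$ be a solution of the limit problem. For every $r$ there is $R$ such that $\varphi_{-R}\leq\varphi\leq\varphi_R$ for $|\lambda|\leq r$.
\end{proposition}
\begin{proof}
By Lemma \ref{LemTest}, the functions $v_y=(\varphi-\varphi_y)_+$ are subharmonic. By \eqref{Profile}, they decrease to $0$ off $\R$ as $y\to+\infty$. The mean value inequality then shows that $a(y,\rho)=\sup_{|\lambda|\leq\rho}v_y$ tends to $0$ for every $\rho$.

For $\rho\leq r+1$ and $0<h\leq1$, \eqref{Profile} gives
\[
v_{y+h}\leq\big(a(y,\rho)-ch^{5/4}\eta\big)_+\qquad\text{for }|\lambda|\leq\rho .
\]
Averaging over discs of radius $h$, we obtain
\[
a(y+h,\rho-h)\leq Ch^{-9/4}a(y,\rho)^2 .
\]
We now perform a De Giorgi iteration. Start from $a_1=a(y,r+1)$ and take successively $h=2^{-j}$, $j\geq1$. The resulting numbers satisfy $a_{j+1}\leq C2^{9j/4}a_j^2$. If $y$ is so large that $64Ca_1\leq1$, induction gives $a_j\leq8^{1-j}a_1$. Since $a(y+1,r)\leq a_j$ for all $j$, we get $\varphi\leq\varphi_{y+1}$ on the disc. The lower bound is obtained in the same way from $(\varphi_y-\varphi)_+$ as $y\to-\infty$.
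\end{proof}

\begin{theorem}[Uniqueness]\label{ThmUnique}
The limit problem at $p$ has at most one solution.
\end{theorem}
\begin{proof}
Let $\varphi,\tilde\varphi$ be two solutions and put $f=\varphi-\tilde\varphi$. By (S2) and Lemma \ref{LemLiouville}, it suffices to show that $f_+$ is subharmonic, and then to exchange the two solutions. The idea is that, wherever $f>0$, some $\varphi_y$ lies strictly between $\tilde\varphi$ and $\varphi$.

Fix a disc, and choose $R$ as in Proposition \ref{PropSandwich} for both solutions. Let $\delta>0$. By \eqref{Profile} there are points $-R=y_0<\dots<y_J=R$ such that $0\leq\varphi_{y_{j+1}}-\varphi_{y_j}\leq\delta$ on the disc. Define
\[
\mu=\tfrac12(\varphi+\tilde\varphi),\qquad s_j=\min\big(1,(\mu-\varphi_{y_j})_+/\delta\big).
\]
By Lemma \ref{LemTest}, the $s_j$ are bounded $H^1$ functions on the disc, and $s_j\geq s_{j+1}$. On the set $\{f>4\delta\}$ we have $\varphi_{-R}+2\delta<\mu\leq\varphi_R$, so that $s_0=1$ and $s_J=0$ there. Moreover, $s_j\neq s_{j+1}$ forces $\varphi_{y_j}<\mu<\varphi_{y_j}+2\delta$. Consequently,
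\begin{equation}\label{Between}
f>4\delta\ \text{ and }\ s_j\neq s_{j+1}\quad\Longrightarrow\quad\tilde\varphi<\varphi_{y_j}<\varphi .
\end{equation}

Let $\zeta\geq0$ be a bounded $H^1$ function with compact support in the disc, vanishing on $\{f\leq4\delta\}$. Then $\zeta=\sum_j\zeta_j$, where $\zeta_j=\zeta\,(s_j-s_{j+1})\geq0$. By \eqref{Between} and (S1), inequality \eqref{Test} applies to $\zeta_j$ both with $v=\varphi-\varphi_{y_j}$ and with $v=\varphi_{y_j}-\tilde\varphi$. Adding the two inequalities and summing over $j$ gives $\int\nabla f\cdot\nabla\zeta\leq0$.

By Lemma \ref{LemTest}(a), $(f-4\delta)_+$ is subharmonic on the disc. Letting $\delta\to0$ shows that $f_+$ is subharmonic.
\end{proof}

\section{Existence of the zero-dispersion limit}

\subsection{Hydrodynamic limit}

We can now state the first main theorem.

\begin{theorem}[Hydrodynamic limit]\label{ThmHydro}
Let $(u^\hbar)$ be an admissible family with initial profile $(\varphi_y)$. For every $p$, the limit problem has a unique solution $\varphi(p;\cdot)$. As $\hbar\to0$, the following hold.
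\begin{itemize}
\item[(i)] $\varphi^\hbar\to\varphi$ locally uniformly on $\R^{d+1}\times(\C\setminus\R)$.
\item[(ii)] The local density of states converges at all times: $\int_{x'}^xg(y,\bt;\lambda)\,dy$ has a limit, which is determined by $\varphi$.
\item[(iii)] $u^\hbar(\cdot,\bt)$ converges weakly in $L^2_{\rm loc}$, locally uniformly in $\bt$, to the function $\bar u$ given by
\begin{equation}\label{ubar}
\int_{x'}^x\bar u(y,\bt)\,dy=\lim_{s\to+\infty}\sqrt{8s}\,\Big[\varphi(x,\bt;is)-\varphi(x',\bt;is)-(x-x')\sqrt{s/2}\Big].
\end{equation}
\end{itemize}
In particular, these limits depend on the family only through its initial profile.
\end{theorem}
\begin{proof}
Let $p^\hbar\to p$. Proposition \ref{PropLimits}, with $\tilde p^\hbar=(y,0)$, shows that subsequential limits of $\varphi^\hbar(p^\hbar;\cdot)$ exist and solve the limit problem at $p$. By Theorem \ref{ThmUnique} they all coincide. Since the sequence $p^\hbar$ is arbitrary, $\varphi$ is continuous and (i) holds.

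The functions $\Phi^\hbar$ then converge as well, because a limit $\Phi$ is determined by its real part and by Proposition \ref{PropLimits}(ii). Statement (ii) follows from \eqref{EstDer}.

For (iii), let $\bt^\hbar\to\bt$, and let $\bar u$ be any weak limit point of $u^\hbar(\cdot,\bt^\hbar)$ in $L^2_{\rm loc}$. Let $I=[x',x]$. For fixed $\lambda$, the function $K*\mathbf 1_I-\mathbf 1_I$ is $O(e^{-c\operatorname{dist}(\cdot,\partial I)/\hbar})$. Hence $\int_IK*u^\hbar\to\int_I\bar u$ along the corresponding subsequence. By \eqref{EstG} and \eqref{EstDer}, the function $\Gamma=\Phi(x,\bt;\cdot)-\Phi(x',\bt;\cdot)$ satisfies
\[
\partial_\lambda\Gamma-\frac{|I|}{2k}+\frac1{4k^3}\int_I\bar u\lesssim\Lambda^{-5/2}.
\]
Integrating from $i\infty$ gives $\Gamma=|I|k+\frac1{2k}\int_I\bar u+O(s^{-3/2})$ at $\lambda=is$. The real part of this identity is \eqref{ubar}, so the limit point is unique.
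\end{proof}

\subsection{Initial data independent of $\hbar$}

\begin{proposition}\label{PropStrong}
If the family is admissible and $u^\hbar(\cdot,0)\to u_0$ in $L^2_{\rm loc}$, then it has the initial profile
\begin{equation}\label{WKBProfile}
\varphi_y(\lambda)=\Re\int_0^y\sqrt{\lambda+u_0(y')}\,dy' .
\end{equation}
\end{proposition}
\begin{proof}See Appendix \ref{AppStrong}.\end{proof}

For rough data we use Bourgain's theorem \cite{Bo}. For fixed $\hbar$ and any $T$, on the line and on the circle, the solution map of \eqref{KdV} on $H^\infty$ extends to a continuous map $L^2\to C([-T,T];L^2)$ that preserves the $L^2$ norm. This gives the second main theorem.

\begin{theorem}[Zero-dispersion limit for arbitrary data]\label{ThmMain}
Let $u_0$ be a real function in $L^2(\R)$, or in $L^2(\R/P\mathbb Z)$ for some period $P$. Let $u^\hbar$ be the solution of \eqref{KdV} with $u^\hbar(\cdot,0)=u_0$. As $\hbar\to0$, $u^\hbar(\cdot,t)$ converges weakly in $L^2$, locally uniformly in $t\in\R$. The limit is given by \eqref{ubar}, where $\varphi$ is the unique solution of the limit problem for the profile \eqref{WKBProfile}.

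If $u_0$ is a Schwartz function, the same holds jointly in the times of any finite number of flows of the KdV hierarchy.
\end{theorem}
\begin{proof}
For each $\hbar$, Bourgain's theorem provides an $H^\infty$ solution $\tilde u^\hbar$ within distance $\hbar$ of $u^\hbar$ in $L^2$ for $|t|\leq1/\hbar$. The family $(\tilde u^\hbar)$ satisfies (A), and its data converge to $u_0$. Proposition \ref{PropStrong} and Theorem \ref{ThmHydro} apply to it. Since the $L^2$ norms are bounded, weak convergence in $L^2_{\rm loc}$ implies weak convergence in $L^2$.

Schwartz data generate global Schwartz solutions of all the flows, so the last statement is case (B).
\end{proof}

\section{Explicit form of the limit problem}\label{SecLabels}

By (S1) and Proposition \ref{PropSandwich}, on any disc the functions $\varphi-\varphi_{-R}$ and $\varphi_R-\varphi$ are subharmonic for large $R$. Therefore $\Delta\varphi$ is a signed measure carried by $\R$, and on that disc
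\begin{equation}\label{MeasureSandwich}
\Delta\varphi_{-R}\leq\Delta\varphi\leq\Delta\varphi_R .
\end{equation}
In this section, the values of $\varphi$ on $\R$ are its Sobolev trace.

\begin{proposition}\label{PropMonotone}
Suppose that every $\Delta\varphi_y$ is absolutely continuous on $\R$. Then $\Delta\varphi(p;\cdot)=\nu(p;\lambda)\,d\lambda$ with $\nu(p;\cdot)\in L^1_{\rm loc}(\R)$. For all $p,p'$ and almost every $\lambda\in\R$,
\begin{equation}\label{Monotone}
\big(\varphi(p;\lambda)-\varphi(p';\lambda)\big)\big(\nu(p;\lambda)-\nu(p';\lambda)\big)\geq0 .
\end{equation}
\end{proposition}
\begin{proof}
The first claim follows from \eqref{MeasureSandwich}. Let $v=\varphi(p;\cdot)-\varphi(p';\cdot)$, so that $|v|$ is subharmonic by Proposition \ref{PropLimits}. By mollification, every bounded compactly supported $\zeta\in H^1$ satisfies
\begin{equation}\label{Green}
-\int\nabla v\cdot\nabla\zeta=\int_\R\zeta\,\big(\nu(p;\lambda)-\nu(p';\lambda)\big)\,d\lambda .
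\end{equation}
Taking $\zeta=\xi v_+$ with $0\leq\xi\in C_c^\infty$ and using \eqref{Test} gives $v_+\cdot(\nu(p)-\nu(p'))\geq0$ almost everywhere. Exchanging $p$ and $p'$ completes the proof.
\end{proof}

For the profile \eqref{WKBProfile} and real $\lambda$, we have $\varphi_y(\lambda)=\ell(y;\lambda)$ and $\Delta\varphi_y=n(y;\lambda)\,d\lambda$, where
\begin{equation}
\ell(y;\lambda)=\int_0^y\mathbf 1_{\{\lambda+u_0>0\}}\sqrt{\lambda+u_0}\,dy',\qquad
n(y;\lambda)=\int_0^y\frac{\mathbf 1_{\{\lambda+u_0<0\}}}{\sqrt{-\lambda-u_0}}\,dy' .
\end{equation}
Thus $\ell$ is the tunnelling action and $n$ is proportional to the classical travel time.

\begin{theorem}[Boundary value problem for the limit]\label{ThmLabels}
In the setting of Theorem \ref{ThmMain}, $\varphi(p;\cdot)$ is the only function $\varphi\in H^1_{\rm loc}\cap L^\infty_{\rm loc}$ with the following properties. It is even in $\Im\lambda$, it satisfies {\rm(S2)}, its Laplacian is a measure $\nu(\lambda)\,d\lambda$ on $\R$, and for almost every real $\lambda$ there is a label $X(\lambda)\in\R$ such that
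\begin{equation}\label{Labels}
\varphi(\lambda)=\ell(X(\lambda);\lambda),\qquad\nu(\lambda)=n(X(\lambda);\lambda).
\end{equation}
\end{theorem}
\begin{proof}
For almost every $\lambda$, the functions $\ell$ and $n$ are finite, continuous and nondecreasing in $y$, by Fubini's theorem, and the set $\{u_0=-\lambda\}$ is null. Since $\|u_0\|_2<\infty$, their sum is then an increasing bijection of $\R$. Define $X$ by $\ell(X)+n(X)=\varphi+\nu$.

Apply \eqref{Monotone} with $p'=(y,0)$ for all rational $y$, and let $y\to X$. This gives $(\varphi-\ell(X))(\nu-n(X))\geq0$. The two factors have sum zero, so both vanish.

Conversely, let $\varphi$ have the stated properties and put $v=\varphi-\varphi_y$. At almost every real point where $v>0$, we have $X>y$, hence $\nu\geq n(y)$. The identity \eqref{Green} and Lemma \ref{LemTest}(a) show that $v_+$ is subharmonic. The same holds for $(-v)_+$. Thus (S1) holds, and Theorem \ref{ThmUnique} applies.
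\end{proof}

The solutions $u^\hbar$ overshoot the range of their data, but their limit does not.

\begin{corollary}[Maximum principle]\label{CorMax}
In the setting of Theorem \ref{ThmMain}, $u_0\geq a$ implies $\bar u\geq a$, and $u_0\leq b$ implies $\bar u\leq b$.
\end{corollary}
\begin{proof}
Let $h>0$ and $\gamma=\varphi(x+h,\bt;\cdot)-\varphi(x,\bt;\cdot)$. This function is nonnegative and subharmonic.

If $u_0\geq a$, then $\gamma$ is harmonic off $(-\infty,-a]$ by \eqref{MeasureSandwich}. The function $(h\Re\sqrt{\lambda+a}-\gamma)_+$ is subharmonic off this half-line and tends to $0$ on it. It is therefore subharmonic on $\C$, and it vanishes by Lemma \ref{LemLiouville}.

If $u_0\leq b$, then locally $\gamma\leq\varphi_R-\varphi_{-R}$, which is continuous and vanishes on $(-\infty,-b]$. The same argument shows that $(\gamma-h\Re\sqrt{\lambda+b})_+=0$.

In both cases we conclude with \eqref{ubar}.
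\end{proof}

\section{Examples}\label{SecExamples}

We now describe how the known regimes appear in the general theory.

\subsection{Before the gradient catastrophe}

Let $u_0\in H^\infty(\R)$. As long as the solution $v$ of $v_t=6vv_x$ is smooth, $u^\hbar\to v$ strongly \cite{MR}. Proposition \ref{PropStrong}, applied at time $t$, gives $\partial_x\varphi=\Re\sqrt{\lambda+v}$. Thus $\partial_x\Phi$ lives on the double cover of the $\lambda$-sphere branched at $-v$ and $\infty$. This is the genus zero situation of the formal solutions in \cite{MA}. Theorem \ref{ThmLabels} provides its continuation to all times.

\subsection{One well and several wells}

Let $u_0\leq0$ be a single decaying well. For $\lambda<0$ we have $\ell=0$, so $\varphi=0$ on the negative axis. For $0<\lambda<-\min u_0$, the curve $y\mapsto(\ell,n)$ consists of a horizontal half-line at a height $n_-$, a vertical segment at an abscissa $\ell_*$, and a horizontal half-line at a height $n_+$. Condition \eqref{Labels} becomes
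\[
n_-\leq\nu\leq n_+,\qquad\varphi<\ell_*\Rightarrow\nu=n_-,\qquad\varphi>\ell_*\Rightarrow\nu=n_+ .
\]
These are the variational conditions of the constrained problem of Lax and Levermore \cite{LL}. Theorem \ref{ThmMain} shows that they hold for the unmodified initial datum.

For several wells, the curve is a staircase with one vertical step for each well. The limit therefore depends only on the travel times in the wells and on the tunnelling actions between them. Near-coincidences between eigenvalues of different wells have no effect on it.

\subsection{Soliton gases}

A multisoliton solution with eigenvalues in $[-\kappa^2,0)$ satisfies $-2\kappa^2\leq u\leq0$ \cite{Mar}. Hence every family of multisoliton solutions with bounded amplitudes satisfies (A), whatever the number and the positions of the solitons. If it has an initial profile, Theorem \ref{ThmHydro} gives its hydrodynamic limit.

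To compare with the kinetic equation, assume for this computation only that $\varphi$ vanishes on the negative axis, that $\nu$ exists, and that $\varphi$ and $\nu$ are regular enough to be differentiated in $(x,t)$, also under the integral sign. By \eqref{Monotone}, the product of the linear forms $d\varphi$ and $d\nu$ is nonnegative, so that $\varphi_t\nu_x=\varphi_x\nu_t$.

For $k>0$, put $f=k\nu_x/\pi$ and $s=-\nu_t/\nu_x$, and let $\mathcal G(k,k')=\log\big|\frac{k+k'}{k-k'}\big|$ be the Green function of the half-plane $\Re k>0$. Then
\[
\varphi_x=k-\int\mathcal Gf\,dk',\qquad\varphi_t=-4k^3+\int\mathcal G\,sf\,dk' .
\]
The relation $\varphi_t=-s\varphi_x$ and the equality $\nu_{xt}=\nu_{tx}$ become
\[
f_t+(sf)_x=0,\qquad s(k)=4k^2+\frac1k\int\mathcal G(k,k')\big(s(k)-s(k')\big)f(k')\,dk' .
\]
This is the equation of \cite{El}. The limit problem is thus a formulation of it that needs no regularity and has a unique solution.

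\section{Outlooks}

We have shown that the limit $\hbar\to0$ of KdV exists for all square integrable data and is determined by one subharmonicity condition. Several questions remain open.
\begin{itemize}
\item The uniqueness argument uses only the estimates \eqref{Profile} and the behaviour at infinity. We expect the method to apply to other self-adjoint Lax systems of rank two, such as the Toda lattice and the defocusing nonlinear Schr\"odinger equation.
\item To include data that grow in $x$, such as those of the Painlev\'e $1$ hierarchy, one needs a substitute for the uniformly local bound of Definition \ref{DefAdm}.
\item In higher rank, \eqref{Transfer} should be replaced by a statement on all the singular values of the transfer matrix. This suggests a limit problem for maps to buildings, in the spirit of \cite{KNPS}.
\item The regularity of the label $X(\lambda)$ is not studied here. It should govern the genus of the local oscillations, and it is a natural first step towards strong asymptotics for non-analytic data.
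\end{itemize}

\appendix

\section{Proof of Proposition \ref{PropTransfer}}\label{AppTransfer}

We first prove that
\begin{equation}\label{Angle}
\frac{1+|m_\pm|^2}{|\Im m_\pm|}\leq\Pi:=\frac{C\Lambda^3}{\hbar^3\eta}.
\end{equation}
Fix $x$, normalize $\psi_-(x)=1$, and let $J=[x-l,x]$ with $l=c\hbar^2/\Lambda$. Let $Q(y)=1+m_-(x)(y-x)/\hbar$. Taylor's formula and \eqref{Lax} give
\[
\sup_J|\psi_--Q|\leq\frac l{\hbar^2}\big(l|\lambda|+\|u\|_1\big)\sup_J|\psi_-|\leq Cc\sup_J|\psi_-| .
\]
Since $Q$ is affine, $\int_J|Q|^2$ is comparable to $l\sup_J|Q|^2$. For $c$ small we deduce that
\[
\int_J|\psi_-|^2\geq c'l\sup_J|Q|^2\geq c''l\,(l/\hbar)^2(1+|m_-|^2).
\]
Together with \eqref{Weyl}, this gives \eqref{Angle} for $m_-$. The proof for $m_+$ is the same.

Let $S=\left(\begin{smallmatrix}1&1\\m_-&m_+\end{smallmatrix}\right)$. The imaginary parts of $m_\pm$ have opposite signs, so \eqref{Angle} bounds $\|S\|$ and $\|S^{-1}\|$ by $C\Pi^2$. With $e_\pm=\psi_\pm(p)/\psi_\pm(p')$, we have
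\[
M(p,p')=S(p)\operatorname{diag}(e_-,e_+)S(p')^{-1}.
\]
Since $\det M=1$, we get $\log|e_+|=-\log|e_-|+O(\log\Pi)$. Hence $\log\|M\|=\big|\log|e_-|\big|+O(\log\Pi)$, which is \eqref{Transfer}.

Finally, \eqref{Weyl} shows that $\varphi^\hbar+\frac\hbar2\log|\Im m_-|$ increases with $x$. The last statement then follows from \eqref{Angle}.

\section{Proof of Proposition \ref{PropAsymp}}\label{AppAsymp}

By symmetry we may assume $\Im\lambda>0$.

\subsection{Estimates on the Green function}

The free resolvent has kernel $G_0(x-y)$, where $G_0(y)=e^{-k|y|/\hbar}/(2\hbar k)$. Note that $\hbar G_0^2=K/(4k^3)$. Put $f_x(y)=G_0(x-y)u(y)$ and
\begin{equation}\label{DefW}
W(x)=\frac\hbar\eta\|f_x\|^2_{L^2(\R)}=\frac1{4\hbar|\lambda|\eta}\int e^{-2|x-y|\Re k/\hbar}\,u(y)^2\,dy .
\end{equation}
By Minkowski's inequality, $\|W\|_1\lesssim\Lambda^{-5/2}$.

The resolvent identity gives $g-\frac1{2k}=-\hbar\int f_x(y)G(y,x)\,dy$. Moreover $\|G(\cdot,x)\|^2_{L^2(\R)}=|\Im G(x,x)|/\eta$. Therefore
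\begin{equation}\label{Pointwise}
\Big|g-\frac1{2k}\Big|^2\leq W|g|,\qquad\text{and hence}\qquad|g|\leq\frac1{|k|}+W .
\end{equation}
Iterating the resolvent identity once more, and using that the resolvent has norm at most $1/\eta$, we get
\begin{equation}\label{Second}
g=\frac1{2k}-\frac{K*u}{4k^3}+e,\qquad|e|\leq W .
\end{equation}
This proves the second estimate in \eqref{EstG}.

For the first one, let $\mathcal M$ be the centred Hardy--Littlewood maximal function of $u^2$. On any unit interval, $|\{\mathcal M>\sigma\}|\leq C/\sigma$ for all $\sigma>0$. Fix $x$ and put $s=\Lambda+\mathcal M(x)^{1/2}$. At the spectral parameter $is$ we have $W\leq\mathcal Ms^{-5/2}$, so \eqref{Pointwise} gives $|g(is)|\leq2s^{-1/2}$.

For real $E$ we have $|E+is|\leq(3s/\eta)|E+\lambda|$. The Stieltjes representation of $g$ thus gives $|g(\lambda)-g(is)|\leq(6s/\eta)|\Im g(is)|$, and so
\[
|g(\lambda)|\leq14\sqrt s/\eta .
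\]
On $\{\mathcal M\leq\Lambda^2\}$, this bound and \eqref{Pointwise} give $|g-\frac1{2k}|^2\lesssim W\Lambda^{-1/2}$. On $\{\mathcal M>\Lambda^2\}$, it gives $|g-\frac1{2k}|^2\lesssim\mathcal M^{1/2}\Lambda^{-2}$, and the integral of $\mathcal M^{1/2}$ over this part of a unit interval is at most $C/\Lambda$. Both parts contribute $\lesssim\Lambda^{-3}$, which proves \eqref{EstG}.

\subsection{Derivative with respect to the spectral parameter}

Let $\Psi$ be the fundamental matrix with columns $(\psi_\pm,\hbar\partial_x\psi_\pm)^t$, the column of $\psi_-$ coming first, and normalize $\psi_\pm(0;\lambda)=1$. Define
\[
Y=\hbar(\Psi^{-1}\partial_\lambda\Psi)_{1,1}=\partial_\lambda\Phi^\hbar+\hbar\beta,\qquad\beta=g\,\partial_\lambda m_- .
\]
The function $m_-$ maps the upper half-plane to itself, and $|g|\leq1/\Im m_-$. The Schwarz--Pick lemma gives $|\beta|\leq1/\eta$.

If $\hbar\partial\Psi=A\Psi$ for some derivative $\partial$, then
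\[
\partial Y=g\,(-m_+,1)\,(\partial_\lambda A)\,(1,m_-)^t .
\]
The matrix $\partial_\lambda A$ equals $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ for $\partial_x$, and $\left(\begin{smallmatrix}0&-4\\-8\lambda-2u&0\end{smallmatrix}\right)$ for $\partial_t$. Since $g$ is a multiple of $\psi_-\psi_+$, we also have $\hbar^2g_{xx}=2(\lambda+u+m_-m_+)g$. We obtain
\begin{equation}\label{dY}
Y_x=g,\qquad Y_t=2\hbar^2g_{xx}-6(u+2\lambda)g .
\end{equation}
The first identity proves \eqref{EstDer}.

Put $Z=Y-\partial_\lambda\theta$, so that
\begin{equation}\label{ZPhi}
\partial_\lambda(\Phi^\hbar-\theta)(p)=Z(p)-Z(0)+O(\hbar/\eta).
\end{equation}
By \eqref{EstG}, for $0\leq h\leq1$,
\begin{equation}\label{Zx}
Z(x+h,\bt)-Z(x,\bt)\lesssim h^{1/2}\Lambda^{-3/2}.
\end{equation}

In case (A), fix $\chi\in C_c^\infty(\R)$ with $\int\chi=1$. Using \eqref{dY}, \eqref{Second} and $K*u-u=\frac{\hbar^2}{4\lambda}(K*u)_{xx}$, we find
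\[
\frac d{dt}\int\chi Z=\int\big(2\hbar^2\chi''-6\chi u\big)\Big(g-\frac1{2k}\Big)-12\lambda\int\chi e+\frac{3\hbar^2}{4k^3}\int\chi''\,K*u\lesssim\Lambda^{-3/2}.
\]
Together with \eqref{Zx}, this gives, for $p$ in a compact set,
\begin{equation}\label{Zp}
Z(p)-Z(0)\lesssim\Lambda^{-3/2}.
\end{equation}

\subsection{Constant of integration}

Let $\lambda_*=i\hbar^{-4}$, so that $|k|=\hbar^{-2}$ at this point. Consider the equation
\[
z(x)=\frac1\hbar\int_{-\infty}^xe^{-2k(x-y)/\hbar}\big(u(y)-z(y)^2\big)\,dy .
\]
For small $\hbar$, its right-hand side is a contraction on a ball of radius $C/\hbar$ in $L^\infty$. The solution satisfies $\hbar z_x+2kz+z^2=u$ and $\Re(k+z)\geq\frac12\Re k$. Hence $k+z=m_-$. Minkowski's inequality gives $\|z\|_2\leq C/|k|$, and in case (B) the same bound holds in $L^2(\R)$.

From \eqref{Lax} and the Riccati equation we get
\[
\partial_x(\Phi^\hbar-\theta)=z,\qquad\partial_t(\Phi^\hbar-\theta)=2kz^2+2uz+\hbar\,\partial_x(2kz-u).
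\]
The first identity shows that the left-hand side of \eqref{EstX} is $O(\hbar^2)$ at $\lambda_*$. In case (A), testing the second one against $\chi$ shows that the left-hand side of \eqref{EstP} is $O(\hbar)$ at $\lambda_*$.

Now join $\lambda$ to $\lambda_*$ by the polygonal path through $\lambda+i\Lambda$ and $i\Lambda$. Its first two segments have length at most $\Lambda$. On them, $1+|\lambda'|$ is comparable to $\Lambda$ and $\omega(\lambda')\leq C\omega(\lambda)$. On the last segment, $\omega(\lambda')\leq2$. Along this path, a quantity $\lesssim(1+|\lambda'|)^{-3/2}$ has integral $\lesssim\Lambda^{-1/2}$, and $\hbar/\Im\lambda'$ has integral $\lesssim\hbar|\log\hbar|$.

Integrating \eqref{ZPhi} with \eqref{Zx} proves \eqref{EstX}. Integrating it with \eqref{Zp} proves \eqref{EstP} in case (A).

\subsection{The higher flows}

It remains to prove \eqref{EstP} in case (B). As $x\to-\infty$, we have $m_\pm\to\mp k$ and $B_j\to(-4\lambda)^j$. Hence $\Phi^\hbar-\theta$ and $Z$ have limits that do not depend on $\bt$. It follows that
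\[
(\Phi^\hbar-\theta)(x,\bt)=\int_{-\infty}^xz(y,\bt)\,dy-\int_{-\infty}^0z(y,0)\,dy,\qquad z=m_--k,
\]
and that $Z(p)-Z(0)$ is given by the same formula with $g-\frac1{2k}$ in place of $z$. Put
\[
c=c^\hbar(\bt)=\int_{-\infty}^0\big(u(y,\bt)-u(y,0)\big)\,dy .
\]
In case (B) we have $\|W\|_{L^1(\R)}\lesssim\Lambda^{-5/2}$. For $x$ in a compact set, the function $K*\mathbf 1_{(-\infty,x)}-\mathbf 1_{(-\infty,0)}$ has $L^2(\R)$ norm $\lesssim1$. Thus \eqref{Second} gives
\[
Z(p)-Z(0)+\frac c{4k^3}\lesssim\Lambda^{-3/2}.
\]
At $\lambda_*$, the identity $2kz=u-z^2-\hbar z_x$ gives $\Phi^\hbar-\theta=\frac c{2k}+O(\hbar)$. Integrating along the same path as before, we obtain
\begin{equation}\label{Withc}
\Phi^\hbar(p)-\theta(p)-\frac c{2k}\lesssim\Lambda^{-1/2}+\hbar|\log\hbar| .
\end{equation}

We finally show that $c$ is bounded. Suppose that $|c|\to\infty$ along a sequence $\hbar\to0$, with times $\bt^\hbar$ in a compact set. By \eqref{Transfer} and \eqref{Withc}, the nonnegative subharmonic functions
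\[
|c|^{-1}\hbar\log\|M((0,\bt^\hbar),0;\cdot)\|
\]
are bounded by $C\eta^{-N}$ for $|\lambda|\leq2$, and converge off $\R$ to $\Re\frac1{2k}$. By Lemma \ref{LemDomar} they are uniformly bounded on the unit disc. This is impossible, since $\Re\frac1{2k}$ is unbounded near $0$. Hence $c$ is bounded, and \eqref{Withc} implies \eqref{EstP}.

\section{Proof of Proposition \ref{PropStrong}}\label{AppStrong}

Fix $\lambda\notin\R$, and note that $\|u_0\|_2<\infty$. For a given $x$, the substitution $(\lambda,u)\mapsto(\lambda+u_0(x),u-u_0(x))$ changes neither $g$ nor $\eta$. Put $k_x=\sqrt{\lambda+u_0(x)}$. On the set $\{|u_0|\leq A\}$ we have $\Re k_x\geq a$ for some $a>0$. There, \eqref{DefW} and \eqref{Pointwise} give
\[
\Big|g(x)-\frac1{2k_x}\Big|^2\leq\tilde W(x)\Big(\frac1{|k_x|}+\tilde W(x)\Big),\qquad
\tilde W(x)=\frac1{4\hbar\eta^2}\int e^{-2a|x-y|/\hbar}\,|u^\hbar(y,0)-u_0(x)|^2\,dy .
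\]
The function $\tilde W$ tends to $0$ in $L^1_{\rm loc}$. This follows from the convergence of $u^\hbar(\cdot,0)$, the continuity of translations in $L^2_{\rm loc}$, and the uniformly local bound, which controls the tails.

Since $A$ is arbitrary, $g\to1/(2k_x)$ locally in measure. By the $L^2$ bound in \eqref{EstG}, the convergence also holds in $L^1_{\rm loc}$. The family therefore has an initial profile.

By \eqref{EstDer}, the limit of $\Phi^\hbar(y,0;\lambda)$ has the same $\lambda$-derivative as $\int_0^y\sqrt{\lambda+u_0}\,dy'$. Both functions equal $ky+o(1)$ as $\lambda\to\pm i\infty$, so they coincide. This proves \eqref{WKBProfile}.

\end{document}
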